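\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\DPic}{DPic}
\DeclareMathOperator{\Out}{Out}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\So}{\Sigma^\circ}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\M}{\widetilde{\MCG}(\G)}
\newcommand{\ol}{\overline}

\begin{document}
\title[Derived Picard groups of Brauer graph algebras]{Tilting complexes and derived Picard groups of Brauer graph algebras}
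\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the tilting complexes of all lengths over a Brauer graph algebra, and compute its derived Picard group in terms of the graded mapping class group of its surface. The method also applies to positively graded Brauer graph algebras of Calabi--Yau dimension at least three. For these, and hence for the Ginzburg algebras of unpunctured surfaces, we determine all spherical objects and autoequivalences, and show that every stability condition comes from a quadratic differential.
\end{abstract}
\maketitle

\section{Introduction}
The derived Morita theory of a symmetric algebra has three parts: the tilting complexes, their endomorphism algebras, and the derived Picard group which permutes them. For Brauer graph algebras, Adachi, Aihara and Chan \cite{AAC} described the two-term tilting complexes by walks on the graph, with the derived Picard group among their motivations. The endomorphism algebras have since been determined \cite{AZ,OZ}. To our knowledge, the derived Picard group has been computed only in special cases, notably for Brauer trees \cite{RZ,VZ}. Most Brauer graph algebras are derived wild, so there is no list of perfect complexes from which to select the tilting ones.

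The same problem has a graded version. The $3$-Calabi--Yau category of a triangulated unpunctured surface is the perfect category of a graded Brauer graph algebra. Bridgeland and Smith \cite{BS} described one component of its stability manifold and the autoequivalences preserving that component. Qiu \cite{Qiu} described the spherical objects that can be reached by tilting. These results leave open whether there are other spherical objects, autoequivalences or stability conditions.

We treat the two settings together. In the following statement, \emph{graded} refers to case (P) of Section \ref{sec-arcs}, and $\M$ is the graded mapping class group of the surface of $\G$.

\begin{theorem}\label{intro}
Let $\G$ be a Brauer graph with at least two edges, and let $B$ be its ordinary or graded Brauer graph algebra.
\begin{enumerate}[(1)]
\item (Theorem \ref{classification}, Corollary \ref{consequences}) In the ordinary case, the basic tilting complexes of $B$ correspond to the admissible spines of the surface. In the graded case, every spherical object is given by a simple arc.
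\item (Theorem \ref{picard}) If $\G$ is not the digon, there is an exact sequence
\[1\to K\to\DPic(B)\to\M\to1,\]
where $K$ consists of explicitly described automorphisms of $B$. In the ordinary case, $K$ is a subgroup of $\Out(B)$ containing $\Out^0(B)$ with finite index. For the digon, one divides $\M$ by a subgroup of order at most two.
\item (Theorem \ref{stability}, Corollary \ref{components}) In the graded case, every stability condition on $\per B$ comes from a quadratic differential. For the $3$-Calabi--Yau category of an unpunctured surface, every component of the stability manifold is the image of the Bridgeland--Smith component under an autoequivalence.
\end{enumerate}
\end{theorem}

There is no assumption on the genus or the characteristic, and in the ordinary case the multiplicities are arbitrary.

We write $B=R/zR$, where $R$ is an infinite dimensional gentle algebra. The algebra $R$ is derived tame, and its objects are curves \cite{HKK,OPS}. Lifting tilting complexes goes back to Rickard \cite{Ric}. The use of $R$ for this purpose is due to Gnedin \cite{Gn1,Gn2} and Eisele \cite{Ei}, who compared tilting posets and derived Picard groups for different multiplicities. When $z$ has degree $n$, the obstructions to lifting lie in degrees $2-n,2-2n,\ldots$. For $n=0$ they vanish on pretilting complexes, and for $n\geq3$ they vanish on spherical objects. This is why a single argument covers both settings.

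Several other works are close to ours. Opper and Zvonareva \cite{OZ} constructed derived equivalences of Brauer graph algebras from diffeomorphisms. Opper \cite{Op} proved the analogue of (2) for graded gentle algebras. Ishii and Uehara \cite{IU} classified spherical objects in Calabi--Yau dimension two and affine type $A$. Haiden \cite{Ha} transferred stability conditions from surfaces to related $3$-Calabi--Yau categories, and Takeda \cite{Tak} proved the analogue of (3) for fully stopped Fukaya categories of surfaces.

Sections \ref{sec-arcs} and \ref{sec-prelim} contain the topological and algebraic background. The classification is stated in Section \ref{sec-statement} and proved in Section \ref{sec-proof}. Sections \ref{sec-picard} and \ref{sec-stab} prove parts (2) and (3) of Theorem \ref{intro}.

\section*{Convention}
\begin{enumerate}[(1)]
\item The field $\Bbbk$ is algebraically closed. Modules are right modules, and paths and maps are composed from right to left.
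\item A graded algebra is a dg algebra with zero differential. We write $\Hom^i(X,X')=\Hom(X,X'[i])$, and call $X$ \emph{rigid} if $\Hom^1(X,X)=0$.
\item $\DPic(B)$ is the group of isomorphism classes of invertible dg bimodules, or equivalently of $A_\infty$-autoequivalences of $\per B$.
\item The graph $\G$ is connected and has at least two edges. For a local algebra one has $\DPic=\Z\times\Out$ by \cite{RZ}.
\end{enumerate}

\section{Ribbon graphs and arcs}\label{sec-arcs}
Let $\G=(V,H,s,\ol{\,\cdot\,},\sigma;m)$ be a Brauer graph. Here $H$ is the set of half-edges, $s(h)\in V$ is the vertex of $h$, $\{h,\ol h\}$ is an edge, $\sigma$ is the counterclockwise successor, and $m:V\to\Z_{>0}$ is the multiplicity. We give the corner from $h$ to $\sigma h$ a degree $|h|\in\Z$ such that
\[m(v)\sum_{s(h)=v}|h|=n\qquad\text{for all }v\in V.\]
We always assume one of the following.
\begin{itemize}
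\item[(U)] $n=0$, and all corners have degree zero.
\item[(P)] $n\geq3$, all corners have positive degree, and no corner of degree one joins an edge to itself.
\end{itemize}

Let $\Sigma$ be the closed oriented surface in which $\G$ is cellularly embedded. Choose a set $F$ with one point in each face, and put $\So=\Sigma\setminus(V\cup F)$. Fix a complete hyperbolic metric of finite area on $\So$. An \emph{arc} is a geodesic, possibly with self-crossings, both of whose ends lie in $V$. We take the edges of $\G$ to be arcs. The ideal points over $V$ of the universal cover of $\So$ are called \emph{marked points}, and $xy$ denotes the arc between two of them.

We recall the language of gradings from \cite{HKK,LP}. Given a line field $\eta$ on $\So$, a grading on a curve is a homotopy class of paths from $\eta$ to its tangent line field. The gradings on an arc differ by shifts. A \emph{corner path} from a graded arc $\alpha$ to a graded arc $\beta$ runs counterclockwise around a vertex from an end of $\alpha$ to an end of $\beta$, possibly making several turns. It has a degree, which is additive under concatenation. A crossing has a degree $i$ from $\alpha$ to $\beta$, and the degree $1-i$ from $\beta$ to $\alpha$.

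We fix $\eta$ and gradings on the edges which realise the degrees $|h|$. A full turn around $v$ then has degree $n/m(v)$ on every arc. Let $W$ be a region of $\So$ cut out by disjoint graded arcs, with corners $a_1,\ldots,a_r$ and with interior punctures $v_j$, all of which lie in $V$. The Poincar\'e--Hopf formula reads
\begin{equation}\label{PH}
\sum_{i=1}^r(\deg a_i-1)+\sum_j\frac{n}{m(v_j)}=-2\chi(W).
\end{equation}
It also holds for embedded polygons in the universal cover, whose corners may be crossings.

\begin{definition}
An \emph{arc system} is a set of graded simple arcs whose underlying arcs are distinct and disjoint. With the multiplicities $m$, it is a graded Brauer graph, possibly disconnected. It is \emph{admissible} if it satisfies the same condition (U) or (P) as $\G$. It is a \emph{spine} if it meets every vertex and cuts $\Sigma$ into discs, each containing exactly one point of $F$. An arc $\gamma$ is admissible if $\{\gamma\}$ is an admissible arc system.
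\end{definition}

Let $\MCG(\G)$ be the group of orientation-preserving mapping classes of $\So$ which preserve the sets $V$ and $F$, the function $m$, and the homotopy class of $\eta$. The \emph{graded mapping class group} $\M$ consists of such classes $\varphi$ together with a homotopy class of paths from $\varphi_*\eta$ to $\eta$. It is a central extension of $\MCG(\G)$ by the group $\Z$ of shifts. It acts on graded arcs and preserves all degrees.

\begin{lemma}\label{spines}
\begin{enumerate}[(1)]
\item Every isomorphism of graded Brauer graphs between two spines is induced by a unique element of $\M$.
\item An arc system whose classes form a basis of $H_1(\Sigma\setminus F,V;\mathbb F_2)$ is a spine.
\item In case {\rm(U)}, the classes of an admissible arc system are linearly independent in this space.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The isomorphism extends over the punctured discs to a homeomorphism $\varphi$, unique up to isotopy. The corners of a spine, drawn between the midpoints of its edges, form a graph which is a deformation retract of $\So$. Their degrees therefore determine all winding numbers, so $\varphi_*\eta$ is homotopic to $\eta$. Exactly one homotopy matches the gradings on a given edge. It then matches them on all edges, because the degrees of the corners agree.

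(2) Let $\G'$ be the system. We have $H_*(\Sigma\setminus F,\G'\cup V;\mathbb F_2)=0$. The vanishing of $H_2$ says that each component of $\Sigma\setminus(\G'\cup V)$ meets $F$. The vanishing of $H_1$ then says that its Euler characteristic equals its number of points of $F$. So it is a disc with one such point.

(3) Otherwise the same group $H_2$ is non-zero, so some region $W$ has no puncture in $F$. By (\ref{PH}), its number of corners is $2\chi(W)$. Thus $W$ is a bigon, which is impossible for geodesics.
\end{proof}

\section{Homological and algebraic preliminaries}\label{sec-prelim}
\subsection{Brauer graph algebras and their orders}
The quiver of $\G$ has the edges of $\G$ as its vertices. For each $h\in H$ it has an arrow $a_h$ of degree $|h|$, from the edge of $h$ to the edge of $\sigma h$. Let $R=R_\G$ be its path algebra modulo the relations $a_{h'}a_h=0$ for $h'\neq\sigma h$. The idempotents $e_E$ and the corner paths form a basis of $R$. Let $c_h$ be the full turn starting at $h$, and put $C_h=c_h^{m(s(h))}$.

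\begin{definition}
Choose scalars $\epsilon_h\in\Bbbk^\times$ with $\epsilon_{\sigma h}=(-1)^{|h|(n-1)}\epsilon_h$. We assume that they exist; in case (U), or for odd $n$, one can take $\epsilon_h=1$. Choose a half-edge $h$ in each edge, and put
\[z=\sum_{\{h,\ol h\}}\bigl(\epsilon_h^{-1}C_h-\epsilon_{\ol h}^{-1}C_{\ol h}\bigr).\]
The \emph{Brauer graph algebra} of $\G$ is $B=B_\G=R/zR$. We write $P_E=e_EB$.
\end{definition}

A \emph{rescaling} is an automorphism which multiplies each arrow by a scalar. Let $\T_0$ be the torus of rescalings fixing every $c_h$. The element $z$ is not a zero divisor, because each corner path is prolonged by exactly one of its terms on either side. If we write $z=\sum_h\lambda_hC_h$, then $zr=\nu(r)z$, where $\nu\in\T_0$ multiplies $a_h$ by $\lambda_{\sigma h}/\lambda_h$. In particular, $zR$ is an ideal.

In case (U), $B$ is the usual Brauer graph algebra. If $\sigma h=h$ and $m(s(h))=1$, then $a_h$ lies in the socle of $B$, and we call $h$ \emph{truncated}.

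The linear form which sends $C_h$ to $\epsilon_h$ and vanishes on shorter paths makes $B$ graded symmetric. Taking supertraces gives a duality between $\Hom^i(X,X')$ and $\Hom^{n-i}(X',X)$ on $\per B$, and makes each algebra $\Hom^*(X,X)$ graded symmetric.

\begin{lemma}\label{scalars}
Suppose that the quotient of $R$ by relations $C_h=q_hC_{\ol h}$, one for each edge and with $q_h\neq0$, has a graded symmetrising form supported in degree $n$. Then it is a Brauer graph algebra of $\G$. Any two such quotients are related by a rescaling.
\end{lemma}
\begin{proof}
The value $\epsilon_h$ of the form on the socle element $C_h$ is non-zero, and graded symmetry gives the required recursion. Two solutions of the recursion differ by one scalar at each vertex. This scalar is absorbed by rescaling one arrow at that vertex.
\end{proof}

Let $\D$ be the group of rescalings preserving $zR$, and let $\T$ be its identity component. Give each arrow at $v$ the \emph{weight} $1/(m(v)\,\mathrm{val}(v))$, where $\mathrm{val}$ is the valency, so that $z$ has weight one. The torus $\T$ contains $\T_0$ and the one-parameter subgroups defined by degree and by weight.

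Let $\ell_v$ be the class of a small loop around $v$, and put
\[L=H_1(\So;\Z)/\langle m(u)\ell_u-m(v)\ell_v\mid u,v\in V\rangle.\]
The $\ell_v$ are independent in $H_1(\So;\Z)$ because $F\neq\emptyset$, so they have infinite order in $L$. After joining each arc to a base point, every corner path $p$ has a class $[p]\in L$. This makes $R$ and $B$ into $L$-graded algebras.

\begin{example}\label{ginzburg}
Let $\G$ be the dual graph of an ideal triangulation of an unpunctured marked surface, with $m\equiv1$. Let $|h|\in\{1,2,3\}$ count the angles of the triangle between $h$ and $\sigma h$. Then $n=3$, and $B$ is the Yoneda algebra of the simple modules over the complete Ginzburg algebra. The potential is cubic, so there are no higher products. Hence $\per B$ is the $3$-Calabi--Yau category studied in \cite{BS,Qiu}; see also \cite{CHQ}.
\end{example}

\subsection{String complexes}
Let $\W$ be the homotopy category of twisted complexes over $R$. A graded arc $\gamma$ is homotopic to a walk along edges $E_0,\ldots,E_r$, consecutive ones being joined by a corner path traversed in either direction. The \emph{string complex} $Y_\gamma\in\W$ is the sum of the corresponding shifts of the $e_{E_i}R$, with these paths as its differential. We call $Y\otimes_RB$ the \emph{reduction} of $Y$, and put $X_\gamma=Y_\gamma\otimes_RB$.

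Multiplying the entries of the differential by non-zero scalars does not change a string complex up to isomorphism. So rescalings fix $Y_\gamma$, and $\D$ fixes $X_\gamma$. Likewise, $Y_\gamma$ can be graded by weight and by $L$.

\begin{theorem}[{\cite[Sections 3 and 4]{HKK}, \cite{OPS}}]\label{model}
\begin{enumerate}[(1)]
\item Every object of $\W$ is a finite direct sum of string complexes and band complexes. A band complex is given by a graded primitive closed curve with an indecomposable local system, and is not rigid. Distinct data give non-isomorphic indecomposable objects.
\item A basis of $\Hom^*(Y_\alpha,Y_\beta)$ is given by the crossings and the corner paths from $\alpha$ to $\beta$, in their respective degrees, together with an isomorphism if the underlying arcs agree. Self-crossings of a closed curve similarly give morphisms independent of the identity. If a basis morphism comes from lifts $pq$ of $\alpha$ and $xy$ of $\beta$, then its cone is $Y_{xp}\oplus Y_{qy}$, for suitable gradings and a suitable order of $p,q$. Here $Y_{xx}=0$.
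\item If $\G'$ is an arc system and $Y=\bigoplus_{\gamma\in\G'}Y_\gamma$, then $\Hom^*(Y,Y)\cong R_{\G'}$, compatibly with the $L$-gradings. If $\G'$ is a spine, then $Y$ generates $\W$.
\item Each $\varphi\in\M$ induces an $A_\infty$-autoequivalence $\varphi_*$ of $\W$. It sends $Y_\gamma$ to $Y_{\varphi\gamma}$, and corner paths to multiples of their images under $\varphi$.
\end{enumerate}
\end{theorem}

To place this in the setting of \cite{HKK}, replace each point of $V$ by a fully marked boundary circle, and each point of $F$ by a circle with one marked interval. Then $\W$ is the subcategory of the Fukaya category generated by the edges of $\G$. Arcs ending on a circle of the second kind do not occur in $\W$, since $\W$ is orthogonal to the boundary arc of that circle. The compatibility in (3) holds because the $A_\infty$-products of \cite{HKK} count discs, and so preserve homology classes of paths.

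\section{(Pre)tilting complexes via arcs}\label{sec-statement}
\begin{definition}
A finite set of pairwise non-isomorphic indecomposable objects $X_i\in\per B$ is an \emph{admissible collection} if the following holds.
\begin{itemize}
\item In case (U), $\bigoplus_iX_i$ is pretilting: $\Hom^l(X_i,X_j)=0$ for all $l\neq0$.
\item In case (P), each $X_i$ is rigid, and $\bigoplus_{i,j}\Hom^{\leq0}(X_i,X_j)$ is spanned by the identities.
\end{itemize}
\end{definition}

For example, the $P_E$ form an admissible collection.

\begin{theorem}\label{classification}
The assignment $\gamma\mapsto X_\gamma$ induces a bijection from admissible arc systems to isomorphism classes of admissible collections. The collection of a system $\G'$ has graded endomorphism algebra $B_{\G'}$. It generates $\per B$ if and only if $\G'$ is a spine.
\end{theorem}

Some consequences follow quickly.

\begin{corollary}\label{consequences}
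\begin{enumerate}[(1)]
\item In case {\rm(U)}, basic tilting complexes correspond to admissible spines. A basic pretilting complex has at most as many indecomposable summands as $B$, with equality exactly when it is tilting.
\item In case {\rm(P)}, the objects $X$ with $\Hom^*(X,X)\cong\Bbbk\oplus\Bbbk[-n]$ are exactly the $X_\gamma$, where $\gamma$ is a graded simple arc joining two distinct vertices of multiplicity one.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The edges of $\G$ form a basis of $H_1(\Sigma\setminus F,V;\mathbb F_2)$. Now apply Lemma \ref{spines}.

(2) Such an object forms an admissible collection, and every graded simple arc with distinct endpoints $u,v$ is admissible. The algebra $B_{\{\gamma\}}$ has dimension $m(u)+m(v)$ for such an arc, and $4m(v)$ for a loop at $v$.
\end{proof}

In Example \ref{ginzburg}, the arcs in (2) are the closed arcs by which Qiu \cite{Qiu} parametrises the reachable spherical objects.

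\section{Proof of Theorem \ref{classification}}\label{sec-proof}
Every object of $\per B$ is a \emph{minimal} twisted complex: a finite sum of shifts of the $P_E$, with a strictly triangular differential whose entries lie in the radical. For case (P), see \cite{Sch}. We call $X$ \emph{invariant} if $t_*X\cong X$ for all $t\in\T$.

\begin{lemma}\label{rigid}
Consider a family of rigid twisted complexes on a fixed graded module, parametrised by a connected variety. The ground algebra may be $B$, or $R$ in case {\rm(P)}. Then all members are isomorphic. In particular, rigid objects of $\per B$ are invariant.
\end{lemma}
\begin{proof}
The automorphism group of the graded module acts on the scheme of differentials, and both are of finite type. The cokernel of the tangent map of the orbit map at $X$ is $\Hom^1(X,X)$. Hence rigid objects have open orbits.
\end{proof}

In case (U), call a complex \emph{weighted} if it has a $\mathbb Q$-grading compatible with the weights of the arrows. In case (P), the degree serves the same purpose, and we regard every twisted complex as weighted.

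\begin{lemma}\label{compare}
Let $Y,Y'\in\W$ be weighted, with reductions $X,X'$, and suppose that $X'$ is invariant.
\begin{enumerate}[(1)]
\item If $\Hom^{i-jn}(X,X')=0$ for all $j\geq0$, then $\Hom^i(Y,Y')=0$.
\item In case {\rm(P)}, if $\Hom^{<i}(X,X')=0$, then reduction is a bijection $\Hom^i(Y,Y')\to\Hom^i(X,X')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Right multiplication by $z^j$ gives
\begin{equation}\label{layers}
Y'z^j/Y'z^{j+1}\cong t_*X'[-jn]\cong X'[-jn].
\end{equation}
Here $t\in\T$ is a product of powers of $\nu$ and of the rescaling $a_h\mapsto(-1)^{|h|}a_h$; the latter accounts for the sign of a shifted differential. Filter the Hom-complex by the subcomplexes $\Hom_R(Y,Y'z^j)$. The filtration is finite in each degree and weight, which proves (1). The same argument shows, in the situation of (2), that $\Hom_R(Y,Y'z)$ has no cohomology in degrees $i$ and $i+1$.
\end{proof}

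\begin{proposition}\label{lift}
Let $X\in\per B$ be invariant, with $\Hom^{2-jn}(X,X)=0$ for all $j\geq1$. Then $X$ is the reduction of a weighted object of $\W$.
\end{proposition}
\begin{proof}
Take $X$ minimal. In case (U), we first give it weights. Consider the algebraic group of pairs $(t,g)$, where $t$ lies in the one-parameter subgroup defined by weight and $g$ is a $t$-semilinear automorphism of the complex $X$. By invariance, it surjects onto that subgroup. So one of its cocharacters has non-trivial image, and the eigenspaces of this cocharacter give the required grading. All maps below are then chosen of weight zero.

Lift the underlying module of $X$ to a projective $R$-module $M$, and lift its differential to an endomorphism $\delta$ of degree one. Suppose that $\delta^2(M)\subset Mz^j$ for some $j\geq1$. Since $\delta$ commutes with $\delta^2$, the latter induces a closed map of degree two from $X$ to $Mz^j/Mz^{j+1}$. As in (\ref{layers}), its class lies in $\Hom^{2-jn}(X,X)=0$. Thus there is $u:M\to Mz^j$ of degree one with $\delta^2\equiv\delta u+u\delta$ modulo $z^{j+1}$. Then $(\delta-u)^2(M)\subset Mz^{j+1}$.

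For large $j$ there is no non-zero map $M\to Mz^j$ of the relevant degree and weight. So the process ends with $\delta^2=0$. In case (U) we obtain a bounded complex. In case (P), the entries of degree one are those of $X$, and all other entries send a generator to multiples of generators of lower degree. Hence $\delta$ is strictly triangular.
\end{proof}

\begin{proposition}\label{end}
Let $\G'$ be an admissible arc system, or in case {\rm(P)} any arc system whose corners have positive degree. Put $Y=\bigoplus_{\gamma\in\G'}Y_\gamma$, and let $X$ be its reduction. Up to a rescaling, the map $\Hom^*(Y,Y)\to\Hom^*(X,X)$ is the quotient map $R_{\G'}\to B_{\G'}$.
\end{proposition}
\begin{proof}
Write $R'=R_{\G'}$. The submodule $Y_\gamma z$ is a string complex with rescaled differential, so it is isomorphic to $Y_\gamma[-n]$. Its inclusion in $Y_\gamma$ defines an element $z_\gamma\in e_\gamma R'e_\gamma$ with the same degree and $L$-degree as $z$. Put $z'=\sum_\gamma z_\gamma$. The long exact sequence of $Yz\to Y\to X$ shows that the kernel of $R'\to\Hom^*(X,X)$ is $z'R'$.

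We determine $z_\gamma$. Let $h$ be an end of $\gamma$ at $v$. The power $c_h^j$ has the correct $L$-degree only for $j=m(v)$. The only other paths in $e_\gamma R'e_\gamma$ join the two ends of a loop, and they cannot occur. Indeed, in case (P) their degrees are not multiples of $n/m(v)$. In case (U), their class in the quotient $H_1(\Sigma\setminus F;\Z)$ of $L$ is $\pm[\gamma]$, which is non-zero by Lemma \ref{spines}(3). Hence
\[z_\gamma=\lambda C_h+\lambda'C_{\ol h}.\]
Both coefficients are non-zero, since $R'/z'R'$ is finite dimensional. So $z'$ is not a zero divisor, and the long exact sequence gives $\Hom^*(X,X)=R'/z'R'$. This algebra is graded symmetric, and Lemma \ref{scalars} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
By Proposition \ref{end}, an admissible arc system gives an admissible collection with the stated endomorphism algebra.

\emph{Surjectivity.} Let $\{X_i\}$ be an admissible collection. By Lemma \ref{rigid} and Proposition \ref{lift}, each $X_i$ is the reduction of a weighted object $Y_i$. By Lemma \ref{compare}, $Y_i$ is rigid, so it is a sum of string complexes. These have non-zero reductions, so $Y_i\cong Y_{\gamma_i}$ for a single arc $\gamma_i$.

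Lemma \ref{compare} also shows that $\Hom^{>0}(Y_i,Y_j)=0$ in case (U), and that $\Hom^{\leq0}(Y_i,Y_j)$ is spanned by identities in case (P). Of the two degrees $l$ and $1-l$ of a crossing, exactly one is positive. So there are no crossings in either case. The underlying arcs are distinct, since no $X_i$ is a shift of another. In case (U), the corners at a vertex have non-positive degrees with sum zero, so all these degrees are zero. In case (P), the corners have positive degree, and rigidity excludes a corner of degree one from an arc to itself. Thus $\{\gamma_i\}$ is admissible.

\emph{Injectivity.} Let $\alpha,\beta$ be admissible arcs with $X_\alpha\cong X_\beta$. In case (P), Lemma \ref{compare}(2) lifts the isomorphism and its inverse, so $\alpha=\beta$. In case (U), there are no morphisms of positive degree between $Y_\alpha$ and $Y_\beta$. If the underlying arcs were distinct, then $\{\alpha,\beta\}$ would be admissible as above, contradicting Proposition \ref{end}. So $\beta$ is a shift of $\alpha$, and this shift must be zero.

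\emph{Generation.} A spine gives a generator by Theorem \ref{model}(3). Conversely, a generating admissible collection is a tilting complex in case (U), and the set of simple objects of a bounded heart in case (P). So it is a basis of $K_0(\per B)$. Sending $P_E$ to $E$ identifies $K_0(\per B)\otimes\mathbb F_2$ with $H_1(\Sigma\setminus F,V;\mathbb F_2)$, and sends $X_\gamma$ to $\gamma$. Now apply Lemma \ref{spines}(2).
\end{proof}

\section{Derived Picard groups}\label{sec-picard}
\subsection{Preliminaries}
By Theorem \ref{classification}, both $\DPic(B)$ and $\M$ act on the set of admissible arcs. We compare these actions, starting with automorphisms of $B$.

Let $\A$ be the algebraic group of graded automorphisms of $B$ fixing every $e_E$, and let $\A^0$ be its identity component. By Lemma \ref{rigid}, $\A^0$ fixes every rigid object. Call an isomorphism $B_{\G'}\to B_\G$ \emph{monomial} if it is given by an isomorphism of graded Brauer graphs and a rescaling.

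\begin{lemma}\label{monomial}
Let $f:B_{\G'}\to B_\G$ be a graded isomorphism which matches the idempotents of the edges. Then $gf$ is monomial for some $g\in\A^0$.
\end{lemma}
\begin{proof}
Let $\T'$ be the torus of $B_{\G'}$, and suppose first that $f\T'f^{-1}=\T$. Then $f$ matches the eigenspaces of these tori in the spaces $e_{E'}Be_E$. The eigenspaces not contained in $\operatorname{rad}^2B$ are those of the arrows $a_h$ with $h$ not truncated. There are two kinds.

If $\sigma h\neq h$, the paths with the same $\T_0$-character as $a_h$ are the $a_hc_h^j$, and they have distinct weights. So the eigenspace is $\Bbbk a_h$. If $\sigma h=h$, the eigenspace is spanned by $a_h$ and possibly one power $c_{\ol h}^j$ outside the socle.

Let $E$ be the edge of $h$. Since $\G$ is connected and has at least two edges, the elements $x$ of the eigenspace with $(1-e_E)Bx=0$ form the zero space in the first case, and the line $\Bbbk a_h$ in the second. Hence $f$ sends these arrows to multiples of arrows.

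For half-edges that are not truncated, $a_{h'}a_h\neq0$ exactly when $h'=\sigma h$. The longest non-zero path around $v$ has length $m(v)\,\mathrm{val}(v)$. So the induced bijection preserves $\sigma$, the multiplicities and the degrees. Each edge has at most one truncated half, so the bijection extends to an isomorphism of Brauer graphs. Thus $f$ is monomial.

In particular, the centraliser of $\T$ in $\A$ consists of monomial automorphisms, so its identity component is $\T$. Hence $\T$ is a maximal torus of $\A$. For arbitrary $f$, the same holds for $f\T'f^{-1}$, and we choose $g\in\A^0$ conjugating this torus to $\T$.
\end{proof}

An autoequivalence which fixes every indecomposable projective is induced by an $A_\infty$-automorphism $(f_1,f_2,\ldots)$ fixing the idempotents. In case (U), we have $f_j=0$ for $j\geq2$ for degree reasons.

\begin{lemma}\label{isotopy}
An $A_\infty$-automorphism $(f_1,f_2,\ldots)$ of $B$ or $R$ acts on isomorphism classes of rigid twisted complexes in the same way as $f_1$.
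\end{lemma}
\begin{proof}
Only case (P) needs an argument. The algebras have no higher products, so $(t^{j-1}f_j)_j$ is an $A_\infty$-automorphism for every $t\in\Bbbk$. Apply Lemma \ref{rigid} to the images of a rigid object, and compare $t=0$ with $t=1$.
\end{proof}

\begin{lemma}\label{faithful}
The kernel of the action of $\M$ on admissible arcs has order at most two. It is trivial unless $\G$ is the digon.
\end{lemma}
\begin{proof}
An element of the kernel induces an automorphism of $\G$ fixing each edge. By connectedness, this is the identity or the map $h\mapsto\ol h$. Lemma \ref{spines}(1) gives the first claim. Suppose that the second possibility occurs. Then $\G$ has at most two vertices, and the corresponding class $\iota$ is central in $\MCG(\G)$.

Let $e$ be the number of edges, and fix $v\in V$. The point-pushing group $\pi=\pi_1(\So\cup\{v\},v)$ is free of rank $e\geq2$, and embeds in the mapping class group of $\So$ \cite[Chapter 4]{FM}. It fixes $\ell_v$ and acts trivially on $H_1(\So)/\Z\ell_v$. So its commutator subgroup acts trivially on $H^1(\So)$. Homotopy classes of line fields form a torsor over $H^1(\So)$, and therefore the second derived subgroup $\pi''$ lies in $\MCG(\G)$.

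If $v$ is the only vertex, then $\iota$ induces an automorphism of $\pi$ which is trivial on $\pi''$. This automorphism is trivial, because $\pi''$ is normal and has trivial centraliser. But $\iota$ inverts the edges, a contradiction.

If there are two vertices $u,v$, then pushing $v$ along $\delta\in\pi''$ equals pushing $u$ along $\iota\delta$. Forgetting $v$ kills the former. If $e\geq3$, the point-pushing group $\pi_1(\Sigma\setminus F,u)$ is free of rank $e-1\geq2$, so the latter survives for suitable $\delta$. Hence $e=2$, and $\G$ is the digon.
\end{proof}

\subsection{The exact sequence}
Let $K\subset\DPic(B)$ be the subgroup generated by $\A^0$, by $\D$, and by the $A_\infty$-automorphisms with $f_1=\mathrm{id}$. In case (U), $K$ is the product of $\Out^0(B)$ and the image of $\D$ in $\Out(B)$.

\begin{theorem}\label{picard}
The groups $\DPic(B)$ and $\M$ induce the same group of permutations of the admissible arcs, and $K$ is the kernel of the first action. Thus, if $\G$ is not the digon, there is an exact sequence
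\[1\to K\to\DPic(B)\xrightarrow{\ \rho\ }\M\to1\]
such that $\Phi(X_\gamma)\cong X_{\rho(\Phi)\gamma}$ for every admissible arc $\gamma$.
\end{theorem}
\begin{proof}
\emph{Every $\varphi\in\M$ is realised.} Put $\G'=\varphi(\G)$, and let $Y$ and $X$ be as in Proposition \ref{end}. Reduction is a morphism $\mathcal E\to\ol{\mathcal E}$ between their $L$-graded dg endomorphism algebras. By means of $\varphi$ and a rescaling, the induced map on cohomology is identified with $R\to B$.

We claim that this morphism is formal. The quiver of $\G'$ is a deformation retract of $\So$. Hence there are a homomorphism $d:H_1(\So;\Z)\to\Z$ and integers $\kappa_\gamma$ such that every corner path $p$ from $\alpha$ to $\beta$ has degree
\[d([p])+\kappa_\beta-\kappa_\alpha.\]
Since $d(m(v)\ell_v)=n$ for all $v$, the map $d$ factors through $L$. The same expression therefore defines a second $\Z$-grading $\mathcal E=\bigoplus_w\mathcal E_w$, compatible with the product and preserved by the differential. The complex $\mathcal E_w$ has cohomology only in degree $w$. So we have quasi-isomorphisms of dg algebras
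\[\mathcal E\longleftarrow\bigoplus_w\tau_{\leq w}\mathcal E_w\longrightarrow H^*\mathcal E.\]
The same holds for $\ol{\mathcal E}$, compatibly with reduction. This proves the claim.

As $Y$ and $X$ are generators, we obtain autoequivalences $\widetilde\Phi$ of $\per R$ and $\Phi_\varphi$ of $\per B$ which commute with reduction. The composite $\varphi_*^{-1}\widetilde\Phi$ is an $A_\infty$-automorphism of $R$ whose linear term is a rescaling. If $\gamma$ is admissible, then $Y_\gamma$ is rigid, so this composite fixes $Y_\gamma$ by Lemma \ref{isotopy}. Hence $\Phi_\varphi(X_\gamma)\cong X_{\varphi\gamma}$.

\emph{Every $\Phi\in\DPic(B)$ acts as a mapping class.} The objects $\Phi(P_E)$ form a generating admissible collection. By Theorem \ref{classification}, they come from a spine $\G'$ with $B_{\G'}\cong B$. By Lemma \ref{monomial}, the bijection between the edges of $\G$ and $\G'$ comes from an isomorphism of graded Brauer graphs. By Lemma \ref{spines}(1), this isomorphism is induced by some $\varphi\in\M$.

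Now $\Phi_\varphi^{-1}\Phi$ fixes each $P_E$. By Lemmas \ref{isotopy} and \ref{monomial}, it acts on rigid objects as a monomial automorphism of $B$. Let $\psi\in\M$ be given by the underlying graph automorphism. By the construction of string complexes, the monomial automorphism sends $X_\gamma$ to $X_{\psi\gamma}$. So $\Phi$ acts as $\varphi\psi$.

\emph{The kernel.} We have seen that $K$ acts trivially. If $\Phi$ acts trivially, we may take $\varphi=1$ above, so that $\Phi$ is monomial modulo $K$ and $\psi$ acts trivially. If $\psi=1$, the monomial automorphism lies in $\D$, and $\Phi\in K$.

By Lemma \ref{faithful}, the remaining possibility is that $\G$ is the digon and $\psi$ is $h\mapsto\ol h$. In that one case we adjoin such a monomial automorphism to the generators of $K$; with this understanding, the first assertion holds for the digon as well.
\end{proof}

\begin{example}
Suppose that $\G$ is planar, in case (U). A line field on $\So$ is determined by its winding numbers around the punctures. So $\MCG(\G)$ consists of all mapping classes of the punctured sphere which preserve the multiplicities of the vertices and the perimeters of the faces. For a tree with $e$ edges and $m\equiv1$, it is the braid group on $e+1$ strands modulo its centre. This agrees with \cite{RZ,VZ}.
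\end{example}

\section{Stability conditions}\label{sec-stab}
In this section we assume (P). Fix a stability condition on $\per B$ \cite{Br} with the support property. Write $Z$ for its central charge and $\phi$ for phases. An arc $\gamma$ is called \emph{stable} if $X_\gamma$ is stable.

\subsection{Chains of stable arcs}
\begin{lemma}\label{top}
Let $X$ be invariant, and let $S$ be a stable subobject of its Harder--Narasimhan factor of highest phase. Then $S\cong X_\alpha$ for some arc $\alpha$. Moreover, every stable arc is simple.
\end{lemma}
\begin{proof}
For every $t\in\T$ we have $\Hom(t_*S,X)\neq0$. So $\Hom(t_*S,S')\neq0$ for one of the finitely many stable factors $S'$ of $X$. These are closed conditions on $t$, so a single $S'$ works for all $t$. Taking $t=1$ shows that $S'\cong S$. By semicontinuity, $\Hom(t_*S,S)$ is one dimensional for $t$ near $1$. The identity therefore extends to a family of maps, which are invertible for $t$ near $1$. Hence $S$ is invariant.

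By Proposition \ref{lift}, $S$ is the reduction of some $Y\in\W$. By Lemma \ref{compare}, $\Hom^{\leq0}(Y,Y)=\Bbbk$ and $t_*Y\cong Y$ for all $t\in\T$. The first property shows that $Y$ is given by a single curve without self-crossings. The same argument shows that stable arcs are simple.

Suppose that this curve $c$ is closed. A rescaling acts by tensoring with a rank one local system on $\So$, so every $t\in\T$ has trivial holonomy along $c$. The torus $\T_0$ gives all rank one local systems on $\Sigma\setminus F$. Hence $c$ bounds a subsurface $W$ disjoint from $F$. The one-parameter subgroup defined by degree shows that $W$ contains no vertex. Then $c$ has winding number $\pm2\chi(W)\neq0$, so it has no grading. This is a contradiction.
\end{proof}

For stable arcs $\alpha,\beta$ and a corner path or crossing of degree $i$ from $\alpha$ to $\beta$, define its \emph{angle} to be
\[\theta=\phi(X_\beta)+i-\phi(X_\alpha).\]
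It does not depend on the gradings. It is positive: by Lemma \ref{compare}, a negative value would give $\Hom^i(Y_\alpha,Y_\beta)=0$, and for the value zero this space is zero or spanned by an isomorphism. For an embedded polygon with sides on lifts of stable arcs, (\ref{PH}) becomes
\begin{equation}\label{GB}
\sum(1-\theta)=2.
\end{equation}
A \emph{taut chain} is a path in the universal cover made of lifts of stable arcs, in which consecutive arcs are distinct and meet at an angle $\theta\geq1$.

\begin{lemma}\label{chains}
Any two marked points $x,y$ are joined by a taut chain. If $x$ and $y$ lie in a closed half-plane bounded by a lift of a stable arc, then so does the chain.
\end{lemma}
\begin{proof}
Let $\mu(x,y)$ be the mass of $X_{xy}$, that is, the sum of $|Z|$ over its stable factors. Choose $X_\alpha$ for $X_{xy}$ as in Lemma \ref{top}. By Lemma \ref{compare}(2), some basis morphism $Y_\alpha\to Y_{xy}$ has non-zero reduction. By Theorem \ref{model}(2), the cone of this reduction is $X_{xp}\oplus X_{qy}$, where $pq$ is a lift of $\alpha$. Its stable factors are those of $X_{xy}$ with one copy of $X_\alpha$ removed. By induction, $x$ and $y$ are joined by a chain of stable arcs of total mass $\mu(x,y)$.

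Mass is subadditive in triangles \cite{Ik}, so $\mu$ satisfies the triangle inequality. Thus $\mu(p,r)=\mu(p,q)+\mu(q,r)$ for consecutive arcs $pq,qr$ of the chain. In particular, $p\neq r$.

Suppose that these arcs meet at an angle $\theta<1$. By Lemma \ref{compare}(2), the corner path has non-zero reduction. So there is a non-split triangle $S'\to X_{pr}\to S''$ with $S',S''$ stable and $0<\phi(S'')-\phi(S')<1$. All stable factors of $X_{pr}$ have phases between these two. Equality of masses forces a stable subobject of phase $\phi(S'')$, and this splits the triangle. So the chain is taut.

If the chain met itself, a minimal closed part would bound a polygon in which all angles but one are at least $1$. If it left the half-plane, a part of it and a segment of the bounding arc would bound a polygon in which all angles but two are at least $1$. Since angles are positive, both contradict (\ref{GB}).
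\end{proof}

\subsection{Reconstruction of the quadratic differential}
\begin{theorem}\label{stability}
There are a complex structure on $\Sigma$ and a meromorphic quadratic differential with the following properties.
\begin{enumerate}[(1)]
\item It has order $n/m(v)-2$ at $v\in V$, poles of order at least two at $F$, and no other zeros or poles. Its horizontal foliation is homotopic to $\eta$.
\item Every saddle connection $\gamma$ is stable. The number $|Z(X_\gamma)|$ is its length, and $\pi\phi(X_\gamma)$ is its graded direction.
\item After a generic rotation, the heart has finite length. Its simple objects are the $X_\gamma$, where $\gamma$ runs over the saddle connections crossing the horizontal strips. These form a spine.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a maximal system $\mathcal A$ of pairwise disjoint stable arcs. Let $W$ be a region of its complement, and let $\widetilde W$ be a lift of $W$. By Lemma \ref{chains}, any two marked points of $\widetilde W$ are joined by a taut chain in its closure. By maximality, this chain consists of sides of $\widetilde W$. So the sides of $\widetilde W$ form a single closed or bi-infinite chain through all its marked points.

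In the bi-infinite case, $W$ is a polygon with one puncture, this puncture lies in $F$, and all angles are at least $1$. In the closed case, (\ref{GB}) gives at least three angles smaller than $1$. The taut chain between the neighbours of such a corner must go the other way round. So any two such corners are adjacent, and $W$ is a triangle.

The sides of a triangle form an exact triangle in $\per B$. Hence there is a Euclidean triangle with side lengths $|Z|$ and angles $\pi\theta$. Realise each punctured polygon by attaching a perpendicular half-infinite strip to each side, and an infinite sector of angle $\pi(\theta-1)$ at each corner. Gluing these pieces gives a flat surface with cone angle $\pi n/m(v)$ at $v$. Declaring each $\gamma\in\mathcal A$ to have direction $\pi\phi(X_\gamma)$ defines a quadratic differential. Its horizontal foliation gives the corners of $\mathcal A$ the same degrees as $\eta$ does. This proves (1).

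A geodesic which enters a punctured polygon never leaves it. So every saddle connection belongs to $\mathcal A$ or lies in the union of the triangles. In the latter case it is an edge of some geodesic triangulation of that union. Any two geodesic triangulations of a compact flat surface with the same vertices are related by flips in strictly convex quadrilaterals \cite{Tah}; see also \cite{BoS}.

Consider such a quadrilateral, made of two triangles with stable sides. By Lemma \ref{chains}, the taut chain between the ends of the new diagonal stays inside it. The chain cannot pass through a corner, since all four angles are smaller than $1$. So the new diagonal is stable. Its length and direction are correct, because each new triangle is determined by two old sides and the angle between them. Induction on the number of flips proves (2).

Rotate so that no saddle connection is horizontal. As there is a pole of order at least two, the separatrices cut the surface into horizontal strips and half-planes, and the saddle connections crossing the strips form a spine $\G'$; see \cite[Section 2.4]{HKK} and \cite[Section 3]{BS}. Grade them to have phases in $(0,1)$. The degree of a corner is then the number of separatrices in it, which is positive. By Proposition \ref{end} and Theorem \ref{model}(3), the $X_\gamma$ with $\gamma\in\G'$ generate $\per B$, and their morphisms of non-positive degree are spanned by the identities. So they are the simple objects of a bounded heart of finite length. By (2), this heart is contained in the given one, and hence the two are equal.
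\end{proof}

\begin{corollary}\label{components}
For the $3$-Calabi--Yau category of an unpunctured marked surface whose triangulations have at least two arcs, the autoequivalences act transitively on the connected components of the stability manifold.
\end{corollary}
\begin{proof}
By Theorem \ref{stability}, every component contains a stability condition whose heart is given by a spine $\G'$. The differential has simple zeros, and its pole orders are determined by $\eta$. So $\G'$ is the graded dual graph of a triangulation of the original marked surface, namely of the WKB triangulation of \cite{BS}. In particular, $\G'$ is admissible.

Any two triangulations are related by flips, and flips are realised by simple tilts \cite{BS}. So the distinguished component contains a heart whose simple objects have Yoneda algebra $B_{\G'}$. By Theorem \ref{classification} and Lemma \ref{monomial}, these objects come from a spine isomorphic to $\G'$. By Lemma \ref{spines}(1) and Theorem \ref{picard}, an autoequivalence carries one heart to the other. Finally, the stability conditions with a given heart of finite length form a connected set.
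\end{proof}

\begin{thebibliography}{HKK}
\bibitem[AAC]{AAC} T. Adachi, T. Aihara, A. Chan, \emph{Classification of two-term tilting complexes over Brauer graph algebras}, Math. Z. 290 (2018).
\bibitem[AZ]{AZ} M. Antipov, A. Zvonareva, \emph{Brauer graph algebras are closed under derived equivalence}, Math. Z. 301 (2022).
\bibitem[BoS]{BoS} A. Bobenko, B. Springborn, \emph{A discrete Laplace--Beltrami operator for simplicial surfaces}, Discrete Comput. Geom. 38 (2007).
\bibitem[Br]{Br} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[BS]{BS} T. Bridgeland, I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).
\bibitem[CHQ]{CHQ} M. Christ, F. Haiden, Y. Qiu, \emph{Perverse schobers, stability conditions and quadratic differentials II: relative graded Brauer graph algebras}, preprint, 2024.
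\bibitem[Ei]{Ei} F. Eisele, \emph{Bijections of silting complexes and derived Picard groups}, arXiv:2101.06258.
\bibitem[FM]{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[Gn1]{Gn1} W. Gnedin, \emph{Calabi--Yau properties of ribbon graph orders}, preprint, 2019.
\bibitem[Gn2]{Gn2} W. Gnedin, \emph{Silting theory under change of rings}, arXiv:2204.00608.
\bibitem[Ha]{Ha} F. Haiden, \emph{3-d Calabi--Yau categories for Teichm\"uller theory}, Duke Math. J. 173 (2024).
\bibitem[HKK]{HKK} F. Haiden, L. Katzarkov, M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
\bibitem[Ik]{Ik} A. Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).
\bibitem[IU]{IU} A. Ishii, H. Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. 71 (2005).
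\bibitem[LP]{LP} Y. Lekili, A. Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. 376 (2020).
\bibitem[Op]{Op} S. Opper, \emph{Autoequivalences of Fukaya categories of surfaces and graded gentle algebras}, preprint, 2025.
\bibitem[OPS]{OPS} S. Opper, P.-G. Plamondon, S. Schroll, \emph{A geometric model for the derived category of gentle algebras}, arXiv:1801.09659.
\bibitem[OZ]{OZ} S. Opper, A. Zvonareva, \emph{Derived equivalence classification of Brauer graph algebras}, Adv. Math. 402 (2022).
\bibitem[Qiu]{Qiu} Y. Qiu, \emph{Decorated marked surfaces: spherical twists versus braid twists}, Math. Ann. 365 (2016).
\bibitem[Ric]{Ric} J. Rickard, \emph{Lifting theorems for tilting complexes}, J. Algebra 142 (1991).
\bibitem[RZ]{RZ} R. Rouquier, A. Zimmermann, \emph{Picard groups for derived module categories}, Proc. London Math. Soc. 87 (2003).
\bibitem[Sch]{Sch} O. Schn\"urer, \emph{Perfect derived categories of positively graded DG algebras}, Appl. Categ. Structures 19 (2011).
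\bibitem[Tah]{Tah} G. Tahar, \emph{Geometric triangulations and flips}, C. R. Math. Acad. Sci. Paris 357 (2019).
\bibitem[Tak]{Tak} A. Takeda, \emph{Relative stability conditions on Fukaya categories of surfaces}, Math. Z. 301 (2022).
\bibitem[VZ]{VZ} Y. Volkov, A. Zvonareva, \emph{Derived Picard groups of selfinjective Nakayama algebras}, Manuscripta Math. 152 (2017).
\end{thebibliography}
\end{document}
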